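\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\E{\mathbf{E}}
\newcommand\Prob{\mathbf{P}}
\newcommand\primes{\mathcal{P}}
\newcommand\G{\mathcal{G}}
\newcommand\Sy{\mathcal{S}}
\newcommand\Nil{\mathcal{N}}
\newcommand\D{\mathcal{D}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Nilpotent polynomial configurations in the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
L\^e and Wolf proved that relatively dense sets of primes contain polynomial progressions whose step is $p-1$ for a prime $p$. We extend this from translations of $\Z$ to triangular polynomial maps of $\Z^n$, which need not commute, and so obtain Leibman's nilpotent Szemer\'edi theorem in the primes. No general position hypothesis is needed, and the number of configurations has the correct order of magnitude. The prime $p$ can be confined to a single set whose counting function grows only just faster than all powers of the logarithm, and this is best possible.
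\end{abstract}

\maketitle

\section{Introduction}

The polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{bl} was carried over to dense sets of primes by Tao and Ziegler \cite{tz}, and to shifted prime steps by Wooley and Ziegler \cite{wz} and by Frantzikinakis, Host and Kra \cite{fhk}. L\^e and Wolf \cite{lw} showed that both restrictions can be imposed at once.

\begin{theorem}[L\^e--Wolf]\label{thm:lw}
If $P_1,\dots,P_k\in\Z[m]$ vanish at $0$ and $A$ has positive upper density in the set $\primes$ of primes, then $a+P_1(p-1),\dots,a+P_k(p-1)\in A$ for some $a\in\Z$ and $p\in\primes$. One may use $p+1$ instead of $p-1$.
\end{theorem}

For dense sets of lattice points, the polynomial Szemer\'edi theorem holds in every dimension \cite{bl}, and Leibman \cite{leibman} proved it for nilpotent groups. Less of this has been transferred to the primes. Linear configurations in dense subsets of $\primes^n$ were found by Tao and Ziegler \cite{tz-multi}, Cook, Magyar and Titichetrakun \cite{cmt}, and Fox and Zhao \cite{fz}. Lott, Magyar, Petridis and Pintz \cite{lmpp} treated configurations $x+P_i(m)v_i$ in general position, with $m$ an integer of polylogarithmic size. In another direction, Krause, Mousavi, Tao and Ter\"av\"ainen \cite{kmtt} gave density bounds in $\Z$ for certain progressions with shifted prime step.

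We prove the nilpotent version of Theorem \ref{thm:lw}. Given positive integers $\theta=(\theta_1,\dots,\theta_n)$, put $B_N=[N^{\theta_1}]\times\dots\times[N^{\theta_n}]$. The \emph{relative upper density} of $A\subseteq\primes^n$ is $\limsup_N|A\cap B_N|/|\primes^n\cap B_N|$. We call
\[
T(x,m)=\bigl(x_1+P_1(m),\ x_2+P_2(x_1,m),\ \dots,\ x_n+P_n(x_1,\dots,x_{n-1},m)\bigr)
\]
a \emph{$\theta$-triangular map} if the $P_j$ are rational polynomials, $T(x,0)=x$, and each monomial $x^\alpha m^l$ of $P_j$ has $\alpha\cdot\theta<\theta_j$. The last condition makes $B_N$ almost invariant under $T(\cdot,m)$.

\begin{theorem}\label{thm:main}
Let $T_1,\dots,T_k$ be distinct $\theta$-triangular maps. Every $A\subseteq\primes^n$ of positive relative upper density contains $k$ distinct points
\[T_1(x,p-1),\ \dots,\ T_k(x,p-1)\]
with $x\in\Z^n$ and $p$ prime.

More precisely, let $r$ be the number of distinct polynomials among the coordinates of the $T_i$. Let $0<\eps<\min_j\theta_j$ satisfy $\alpha\cdot\theta+l\eps<\theta_j$ for all the monomials above. If $|A\cap B_N|\ge\delta|\primes^n\cap B_N|$ and $N$ is large, then at least
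\[c\,\frac{|B_N|\,N^\eps}{(\log N)^{r+1}}\]
pairs $(x,p)$ with $p\le N^\eps$ give such a configuration in $A\cap B_N$. Here $c>0$ depends only on $\delta,\eps,\theta$ and the $T_i$. Both assertions also hold with $p+1$ in place of $p-1$.
\end{theorem}

An upper bound sieve shows that the count is sharp up to the value of $c$. The case $n=1$ gives Theorem \ref{thm:lw}, and maps whose $P_j$ do not involve $x$ give all polynomial translates in $\primes^n$. A non-commutative example, with $\theta=(1,1,2)$ and $m=p-1$, is
\[(a,b,c),\qquad (a+m,\ b,\ c),\qquad (a,\ b+m^2,\ c+am^2).\]
Giving the $(i,j)$ entry of a matrix the exponent $j-i$, we obtain the following special case.

\begin{corollary}
Consider the upper unitriangular matrices of a fixed size whose entries $x_{ij}$, $i<j$, are prime, and measure density along the boxes $x_{ij}\le N^{j-i}$. Let $g_1,\dots,g_k$ be upper unitriangular matrices over $\Q[m]$ with $g_i(0)=I$. Every set of positive relative upper density contains $xg_1(p-1),\dots,xg_k(p-1)$ for some matrix $x$ and prime $p$.
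\end{corollary}

Our second result determines how few primes $p$ are needed.

\begin{theorem}\label{thm:thin}
Let $\omega(X)\to\infty$. There is a set $\Pi\subseteq\primes$ with $|\Pi\cap[X]|\le(\log X)^{\omega(X)}$ for all large $X$ such that the first assertion of Theorem \ref{thm:main} holds with $p\in\Pi$, for all $n$, $\theta$, $T_i$ and $A$. Conversely, if $|\Pi\cap[X]|\le(\log X)^K$ for a fixed $K$ and infinitely many $X$, then even Theorem \ref{thm:lw} fails when $p$ is restricted to $\Pi$.
\end{theorem}

We follow the sampling strategy of \cite{tz-multi,fz}. This needs asymptotics for arbitrarily large patterns of primes. For polynomial patterns these are open cases of the Bateman--Horn conjecture, an obstacle pointed out in \cite{lmpp}. The usual sieve majorant is no substitute, because the density of the primes inside it tends to zero as the pattern grows. Our main ingredient is a majorant that satisfies the polynomial forms condition for \emph{any number of forms}, and in which the primes have a fixed positive density.

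Section \ref{sec:prelim} fixes notation, and Section \ref{sec:overview} derives both theorems from Propositions \ref{prop:forms} and \ref{prop:delete}. Proposition \ref{prop:delete} is illustrated in Section \ref{sec:toy} and proved in Section \ref{sec:general}. Section \ref{sec:forms} proves Proposition \ref{prop:forms}, using a Brun--Titchmarsh inequality for nilsequences established in the appendix.

\section{Preliminaries}\label{sec:prelim}

Fix $\theta$ and $0<\eps<\min_j\theta_j$, and let $N\to\infty$. Let $w=w(N)\le\log\log\log N$ be any function tending to infinity slowly enough. Put $W=\prod_{p<w}p$ and $H=\lfloor N^{\eps/2}\rfloor$, and define
\[\Lambda(a)=\frac{\phi(W)}{W}\log N\quad\text{if $a$ is a prime greater than $H$},\qquad \Lambda(a)=0\quad\text{otherwise}.\]
The vector $b\in\Z^n$ has entries coprime to $W$, and all estimates are uniform in $b$. Note that
\begin{equation}\label{eq:few}
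\sum_{p\mid q,\ p\ge w}\frac1p\le\frac{\log q}{w\log w}=o(1)\qquad\text{if }1\le q\le W^{O(1)}.
\end{equation}

Besides $x=(x_1,\dots,x_n)$ we use any finite number of \emph{step variables} $s=(s_1,\dots,s_d)$. Give $x_j$ weight $\theta_j$ and each step variable weight $\eps$. The weight of a polynomial is its weighted degree. A \emph{form of level $j\ge1$} is an integer polynomial
\[x_j+Q(x_1,\dots,x_{j-1},s),\qquad\text{where $Q(x,0)=0$ and $Q$ has weight less than $\theta_j$.}\]
A \emph{form of level $0$} is a non-zero integer linear form in $s$. A \emph{system} is a finite set of forms in which those of level $0$ are pairwise linearly independent.

Let $\G_d$ be the group, under composition in $x$, of maps $\gamma(x,s)$ whose $j$th coordinate is a form of level $j$ for each $j$. Substituting $\gamma$ for $x$ takes systems to systems and preserves levels. It alters each monomial by terms of smaller weight. Thus $\G_d$ acts faithfully by unitriangular matrices on the polynomials of weight at most $\max_j\theta_j$, and is nilpotent.

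A \emph{box} is the set of $(x,s)$ with $x\equiv b$ and $s\equiv0\pmod W$ for which each $x_j/N^{\theta_j}$ and each $s_i/N^\eps$ lies in a fixed compact interval of positive length. It is \emph{admissible} for a system if the forms of level $0$ are positive on the product of these intervals. On a box, an element $\gamma\in\G_d$ moves $x_j$ by a multiple of $W$ of size $O(N^{\theta_j-c})$, for some $c>0$. The change of variables $x\mapsto\gamma(x,s)$ therefore alters the average of a function of size $N^{o(1)}$ by $o(1)$.

Given $\nu:\Z\to[0,\infty)$, put $\nu_\psi=\nu(\psi)$ for a form $\psi$ of positive level, and $\nu_\psi=\eps\Lambda(\psi+1)$ for a form of level $0$. Write $\nu_\Sy=\prod_{\psi\in\Sy}\nu_\psi$. For steps $p+1$, one uses $\Lambda(\psi-1)$ here and changes nothing else.

\begin{definition}
The function $\nu$ satisfies the \emph{forms condition up to level $j$} if $\E\,\nu_\Sy=1+o(1)$ for every fixed system $\Sy$ of forms of level at most $j$, on every admissible box.
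\end{definition}

At level $0$ the condition does not involve $\nu$. It is then the theorem of Green, Tao and Ziegler on linear equations in primes (\cite[Theorem 5.1]{gt-lin}, together with \cite{gt-mob,gtz}). We also need the following results.

\begin{theorem}[Leibman \cite{leibman}]\label{thm:leib}
Let a nilpotent group act by measure preserving maps on a probability space. Let each of $\gamma_1(t),\dots,\gamma_k(t)$ be a product of powers of fixed group elements, with exponents in $t\Z[t]$. If $E$ has positive measure, then so does $\bigcap_i\gamma_i(t)^{-1}E$ for some $t\ge1$.
\end{theorem}

\begin{lemma}[{\cite[Proposition 10.1]{tz}}]\label{lem:sieve}
Fix $t$, and let $R=N^\eta$ with $\eta>0$ small in terms of $t$ and $\eps$. There is a function $\rho\ge0$ with $\Lambda\ll_\eta\rho$, of size $N^{o(1)}$ on non-zero integers of size $N^{O(1)}$, with the following property. Let $X$ be the intersection of an interval of length at least $H$ with a reduced class modulo $W$. If $h_1,\dots,h_l\in W\Z$ and $l\le t$, then
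\[\E_{x\in X}\prod_{i\le l}\rho(x+h_i)=1+o(1)+O\Bigl(\exp\Bigl(O\Bigl(\sum_p\frac1p\Bigr)\Bigr)-1\Bigr),\]
where $p$ runs over the primes in $[w,R^{\log R}]$ dividing some $h_i-h_{i'}$ with $i\ne i'$.
\end{lemma}

\section{Overview of the proof}\label{sec:overview}

The point of the first proposition is that $C$ does not depend on the system.

\begin{proposition}\label{prop:forms}
There are $C=C(\eps)$ and a function $\nu$ with $\Lambda/C\le\nu\le1+\Lambda$ that satisfies the forms condition up to level $n$.
\end{proposition}

The second allows us to delete weights in the presence of arbitrary functions of the points of a configuration.

\begin{proposition}\label{prop:delete}
Suppose that $0\le\nu\le1+\Lambda$ satisfies the forms condition up to level $j$. Let $\Sy$ be a system of forms of level at most $j$, let $\gamma_1,\dots,\gamma_k\in\G_d$, and let $\psi_0\in\Sy$ not be a coordinate of any $\gamma_i$. Then on every admissible box
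\[\E\,(\nu_{\psi_0}-1)\,\nu_{\Sy\setminus\{\psi_0\}}\prod_{i\le k}f_i(\gamma_i(x,s))=o(1),\]
uniformly in $f_1,\dots,f_k:\Z^n\to[-1,1]$.
\end{proposition}

To make the step a shifted prime, we take it from a finite set $\{tu+t^2v:t\in[J]\}$ of pairwise independent linear forms in two step variables $u,v$. Bergelson, Leibman and Ziegler \cite{blz} used finite IP sets in a similar way. Let $t_0$ be a common denominator for the $T_i$, and put $\gamma_i(t)=T_i(\cdot,tu+t^2v)\in\G_2$ for $t\in t_0\Z$.

\begin{lemma}\label{lem:window}
For every $\delta'>0$ there are $J$ and a non-empty finite set $\Omega\subset\G_2$ such that each $E\subseteq\Omega$ with $|E|\ge\delta'|\Omega|$ contains $\gamma_1(t)\gamma,\dots,\gamma_k(t)\gamma$ for some $\gamma\in\G_2$ and $t\in t_0\Z\cap[J]$.
\end{lemma}

\begin{proof}
Update the coordinates in the order $n,n-1,\dots,1$. This writes $\gamma_i(t_0t)$ as a product of powers of maps that add one monomial to one coordinate, with exponents in $t\Z[t]$. If the lemma fails, take a left F\o lner sequence $\Omega_J$ and counterexamples $E_J\subseteq\Omega_J$. A weak limit of the distributions of $(1_{E_J}(\gamma'\gamma))_{\gamma'\in\G_2}$, with $\gamma$ uniform in $\Omega_J$, is an invariant measure on $\{0,1\}^{\G_2}$ that contradicts Theorem \ref{thm:leib}.
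\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:forms} and \ref{prop:delete}]
We may suppose that $A\subseteq B_N$. Put $\delta'=\delta/(4C^n\theta_1\cdots\theta_n)$. By the prime number theorem and the pigeonhole principle, there is a class $b$ with
\[\E_{x\in B_N,\ x\equiv b}\,1_A(x)\prod_{j\le n}\nu(x_j)\ge3\delta'.\]
Take $\Omega$ and $J$ from Lemma \ref{lem:window}. Let $\Sy$ consist of the coordinates of all members of $\Omega$ and the forms $tu+t^2v$, $t\in[J]$. We average over $x\in B_N$ and $N^\eps/8J^2\le u,v\le N^\eps/4J^2$, in the prescribed classes modulo $W$. For $\gamma\in\Omega$, Proposition \ref{prop:delete} deletes, one at a time, all forms other than the coordinates of $\gamma$. After a change of variables we obtain
\begin{equation}\label{eq:marg}
\E\,\nu_\Sy\,f(\gamma(x,u,v))=\E\,f(x)\prod_{j\le n}\nu(x_j)+o(1)\qquad\text{uniformly for }|f|\le1.
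\end{equation}
Thus $\nu_\Sy$ has mean $1+o(1)$. With respect to this weight, the set $\{\gamma\in\Omega:\gamma(x,u,v)\in A\}$ has mean density at least $3\delta'-o(1)$ in $\Omega$. It therefore has density at least $\delta'$ on an event of weight at least $\delta'$. Only boundedly many pairs $(t,\gamma)$ can occur in Lemma \ref{lem:window}, so for one of them
\begin{equation}\label{eq:pos}
\E\,\nu_\Sy\prod_{i\le k}1_A\bigl(T_i(\gamma(x,u,v),tu+t^2v)\bigr)\gg1.
\end{equation}

Now delete all forms except $tu+t^2v$ and the $r$ coordinates of the maps $\gamma_i(t)\gamma$. Each remaining weight is $O(\log N)$, and the first vanishes unless $p=tu+t^2v+1\le N^\eps$ is prime. The map $(x,u,v)\mapsto(\gamma(x,u,v),p)$ has fibres of size at most $N^\eps$. Hence the number of pairs is
\[\gg W^{-n-2}\,|B_N|\,N^\eps(\log N)^{-r-1}.\]
Since $w$ may tend to infinity arbitrarily slowly, the factor $W^{-n-2}$ may be replaced by a constant. Pairs giving two equal points lie on a fixed hypersurface, and there are only $O(|B_N|)$ of them.
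\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Fix $\theta$, a rational $\eps$, $\Omega$, $J$ and the sign in $p\mp1$. The weight $\nu_\Sy$ is at most $(\log N)^{O(1)}$. Sample $(\log N)^{O(1)}$ pairs $(u,v)$ at random. By Hoeffding's inequality and a union bound, the sample can be chosen so that the sample mean of $\nu_\Sy(\gamma^{-1}(x,u,v),u,v)$ is within $o(1)$ of its full mean, for all $x\in B_N$ and $\gamma\in\Omega$. Then \eqref{eq:marg} holds for the sample, for all $b$ and $f$, and hence so does \eqref{eq:pos}.

This confines $p$ to a set $\Pi_N$ of $(\log N)^{O(1)}$ primes of order $N^\eps$, independent of $A$. For each of these primes the degenerate configurations cover $O(|B_N|/N)$ points, which we remove from $A$ beforehand.

Positive relative upper density persists along powers of two. Enumerate the countably many choices of data above. For the $i$th choice, let $\Pi^{(i)}$ be the union of the $\Pi_N$ over powers of two $N\ge N_i$. Its counting function is at most $(\log X)^{K_i}$, with $K_i$ independent of $N_i$, and its least element tends to infinity with $N_i$. Choose $N_i$ so large that $|\Pi^{(i)}\cap[X]|\le2^{-i}(\log X)^{\omega(X)}$ for all $X\ge3$, and put $\Pi=\bigcup_i\Pi^{(i)}$.

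For the converse we use the deletion argument of \cite{tz-narrow}. Take $k\ge K+2$. Uniformly for $1\le m\le X$, the upper bound sieve gives $O(X(\log\log X)^k/(\log X)^k)$ prime $k$-term progressions in $[X]$ with difference $m$. Remove from $\primes$ the last term of every prime $k$-term progression with difference in $\Pi-1$ or $\Pi+1$. What remains has relative upper density $1$ and contains no such progression.
\end{proof}

\section{A toy example}\label{sec:toy}

We illustrate Proposition \ref{prop:delete} with coordinates $(x,y)$ and one step variable $z$. Consider
\[\E\,(\nu(x+z)-1)\,\nu(x)\nu(y)\nu(y+xz)\,f_1(x,y)f_2(x,y+xz).\]
Replace $z$ by $z+h$, average over $h$, and apply Cauchy--Schwarz with the weight $\nu(x)\nu(y)$. This removes $f_1$ and leaves two copies $f_2(x,y+x(z+h_i))$. After the substitution $y\mapsto y-xz$, neither copy involves $z$. A second application removes both and leaves
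\[\E\,\nu(x)\prod_{i\le2}\nu(y+xh_i)\prod_{l\le2}\nu(y-x(z+h'_l))\prod_{i,l\le2}\bigl(\nu(x+z+h_i+h'_l)-1\bigr).\]
The nine forms are distinct, so this is $o(1)$ by the forms condition. The weight $\nu(x)$, which the two points share, occurs only once at every stage. This is why general position is not needed.

\section{The general case}\label{sec:general}

We use PET induction. As in \cite[Section 6]{lw}, the weights are carried along and do not enter the induction parameter.

\begin{proof}[Proof of Proposition \ref{prop:delete}]
Translating the step variables by multiples of $W$ of size $O(\tau N^\eps)$ changes any average below by $O(\tau)+o(1)$. Indeed, the integrand is bounded by $\prod(1+\nu_\psi)$, and the forms condition applies to the boundary slabs when $\tau>0$ is small.

Since $\psi_0$ is not a coordinate of $\gamma_i$, the form $\psi_0\circ\gamma_i^{-1}$ involves $s$. Choose an integer vector $e$ along which all these forms are non-constant. Replace $s$ by $s+ze$, where $z\in[0,\tau N^\eps]$ is a new step variable. It now suffices to show that
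\begin{equation}\label{eq:pet}
\E\prod_{\psi\in\Sy^*}(\nu_\psi-1)\prod_{\psi\in\Sy\setminus\Sy^*}\nu_\psi\prod_if_i(\gamma_i(x,s,z),s)=o(1)
\end{equation}
whenever $|f_i|\le1$, the set $\Sy^*\subseteq\Sy$ is non-empty, and
\begin{equation}\label{eq:dep}
\psi\circ\gamma_i^{-1}\text{ involves $z$ for all $\psi\in\Sy^*$ and all $i$.}
\end{equation}
If there are no $f_i$, this follows on expanding and using the forms condition.

By absorbing $\gamma_i|_{z=0}$ into $f_i$, we normalise $\gamma_i$ to be the identity at $z=0$. This preserves \eqref{eq:dep}. If $\gamma_i$ is not the identity, let $x_l+Q$ be its first coordinate with $Q\ne0$. Its \emph{position} is $(l,\deg_zQ)$, and its \emph{leading coefficient} is that of $Q$ as a polynomial in $z$. There are finitely many positions. Rank them so that smaller $l$ is higher, and for equal $l$ larger degree is higher. The \emph{type} of the family records the number of distinct leading coefficients at each position. We order types lexicographically, starting from the highest position, and use induction on the type.

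After a change of variables we may assume that the family contains the identity. Then all forms in $\Sy^*$ involve $z$. Let $\Sy_0$ consist of the forms not involving $z$. Let $\Xi(z)$ be the product of the factors in \eqref{eq:pet} that belong to the other forms and to the non-identity maps. Take new step variables $h,h'\in[0,\tau N^\eps]$. By Cauchy--Schwarz, the absolute value of the average in \eqref{eq:pet} is at most
\[(\E\,\nu_{\Sy_0})^{1/2}\bigl(\E\,\nu_{\Sy_0}\,\Xi(z+h)\,\Xi(z+h')\bigr)^{1/2}+O(\tau)+o(1).\]
The first factor is $1+o(1)$. The forms in the second again make up a system, since its three groups of forms are distinguished by their dependence on $h$ and $h'$. Setting $h=h'=0$ shows that \eqref{eq:dep} still holds. After normalisation, $Q(z)$ has become $Q(z+h)-Q(h)$ or $Q(z+h')-Q(h')$, so the type is unchanged. The identity is no longer in the family.

If no maps remain, we are done. Otherwise choose a map $\gamma$ in the lowest occupied position and substitute $\gamma^{-1}$ for $x$, so that each $\gamma_i$ becomes $\gamma_i\gamma^{-1}$. Maps in higher positions keep their position and leading coefficient. At the position of $\gamma$, its leading coefficient is subtracted from all the others, and the maps which shared it move lower or become the identity. So the type decreases, the family contains the identity, and \eqref{eq:dep} is unaffected. By induction the second factor is $o(1)$ for each fixed $\tau$. Letting $\tau\to0$ proves \eqref{eq:pet}.
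\end{proof}

\section{The polynomial forms condition}\label{sec:forms}

\subsection*{Construction of the majorant}
A nilsequence is a function $l\mapsto\Phi(g^lz)$, where $G/\Gamma$ is a nilmanifold with $G$ connected and simply connected, $g\in G$, $z\in G/\Gamma$, and $\Phi$ is real and Lipschitz. Enumerate the nilmanifolds, with a smooth metric on each. A nilsequence has \emph{complexity $\kappa$} if it comes from one of the first $\kappa$ of them and the Lipschitz norm of $\Phi$, including its supremum, is at most $\kappa$.

Partition $\Z$ into intervals of length $H$. A \emph{$q$-cell} is the intersection of one of these with a class modulo $q$. A function is \emph{structured, of complexity $\kappa$}, if for some multiple $q\le W^\kappa$ of $W$ it is a nilsequence of complexity $\kappa$ along each $q$-cell. A Lipschitz function of boundedly many such functions is structured of bounded complexity, as one sees by multiplying the moduli and the nilmanifolds. The following lemma is proved in the appendix.

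\begin{lemma}\label{lem:bt}
There is $C=C(\eps)\ge1$ such that $\E_Y\Lambda F\le C\,\E_YF+o_\kappa(1)$, uniformly over all $W$-cells $Y$ and all structured $F\ge0$ of complexity $\kappa$.
\end{lemma}

We now use the duality argument for dense models (see \cite{gowers}, and \cite{bst} for a related transference with nilsequences). Fix a $W$-cell $Y$, and let $\mathcal F$ be the closed convex hull of the structured functions of complexity $\kappa$ on $Y$. By the minimax theorem,
\[\min_{0\le g\le C}\ \max_{F\in\mathcal F}\E_Y(\Lambda-g)F=\max_{F\in\mathcal F}\bigl(\E_Y\Lambda F-C\,\E_YF_+\bigr).\]
Lemma \ref{lem:bt} gives $\E_Y\Lambda\ll1$. By random sampling, each $F\in\mathcal F$ is therefore within $O_\kappa(l^{-1/2})$, in the norm $\E_Y(1+\Lambda)|\cdot|$, of an average $F'$ of $l$ structured functions. Applying Lemma \ref{lem:bt} to $F'_+$ bounds the right-hand side by $O_\kappa(l^{-1/2})+o_{\kappa,l}(1)$. As $l$ is arbitrary, it is $o_\kappa(1)$. Let $\kappa\to\infty$ slowly, choose a minimising $g$ on each cell, and put
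\[\nu=1+\frac{\Lambda-g}{C}.\]
Then $\Lambda/C\le\nu\le1+\Lambda$. Since $\mathcal F=-\mathcal F$, we also have
\begin{equation}\label{eq:orth}
\E_Y(\nu-1)F=o(1)
\end{equation}
uniformly over $W$-cells $Y$ and structured $F$ of bounded complexity.

\subsection*{Bounded functions}
Fix $j\ge1$ and a box. Let $X$ be the range of $x_j$, and write $y=(x_1,\dots,x_{j-1},s)$. It suffices to prove the forms condition along an arbitrary non-principal ultrafilter on the values of $N$, with an arbitrary choice of $b=b(N)$. From now on functions depend on $N$, and \emph{bounded} means bounded uniformly in $N$.

We write $\int F$ for the ultrafilter limit of the average of $F$ over $X$ and over all random parameters present. Put $\|F\|^2=\int F^2$ and $S^hF(x)=F(x+h)$. All shifts will be multiples of $W$ of size $O(N^{\theta_j-c})$, and all functions will have size $N^{o(1)}$, so $\int$ is shift invariant. Let $\Nil_\sigma$ be the vector space of structured functions of bounded complexity whose nilmanifolds have step at most $\sigma$.

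\begin{lemma}\label{lem:one}
For $k\ge2$ and $D<\theta_j/\eps$ there is $\sigma=\sigma(k,D)$ with the following property. Let $R_1,\dots,R_k\in W\Z[t]$ have degree at most $D$ and coefficients of size $W^{O(1)}$, with $R_1-R_i$ non-constant for $i>1$. Let $t$ be uniform in $[N^{2\eps/3}]$. If $F_1,\dots,F_k$ are bounded and $F_1\perp\Nil_\sigma$, then $\int\prod_iS^{R_i(t)}F_i=0$.
\end{lemma}

\begin{proof}
This is the usual PET argument \cite{bl,cfh}. Subtract from all the polynomials an $R_i$ for which $\deg(R_1-R_i)$ is largest. By Cauchy--Schwarz we may discard the constant ones. It then suffices to prove $\|\E_t\prod_iS^{R_i(t)}F_i\|=0$ for families of non-constant polynomials in which $R_1$ has maximal degree and each $R_1-R_i$, $i>1$, is non-constant.

Suppose that $\deg R_1\ge2$. Choose a member $R$ of least degree, with a leading term different from that of $R_1$ if possible, and with $R=R_1$ otherwise. By van der Corput's lemma it suffices to treat, for all but finitely many fixed $h\ge1$, the non-constant members of the family
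\[R_i(t+h)-R(t),\qquad R_i(t)-R(t).\]
The member $R_1(t+h)-R(t)$ carries $F_1$ and has maximal degree. Also $R_1(t+h)-R_i(t)$ is constant for at most one $h$. So the hypotheses persist, while the type decreases and the size at most doubles. After $O_{k,D}(1)$ steps we reach $K=O_{k,D}(1)$ linear polynomials with slopes $c_1,\dots,c_K$.

In the linear case, pair the average with a bounded function $F_0$, and put $c_0=0$ and $q=\prod_{i\ne1}|c_1-c_i|$. For $h_i\in[H]$, $i\ne1$, substitute
\[t\mapsto t+\sum_{i\ne1}\frac{qh_i}{c_1-c_i},\qquad x\mapsto x-\sum_{i\ne1}\frac{c_iqh_i}{c_1-c_i}.\]
The argument of $F_i$ is independent of $h_i$, and that of $F_1$ moves by $q\sum h_i$. By $K$ applications of Cauchy--Schwarz, the average is $O(\E_{x\in X}\|F_1(x+q\,\cdot)\|_{U^K[KH]})+o(1)$.

If this bound has a positive limit, the inverse theorem for the Gowers norms \cite{gtz} shows that, on a positive proportion of the progressions $x+q[KH]$, the function $F_1$ has correlation $\gg1$ with a nilsequence of bounded complexity and step at most $K$. Apart from negligible ends, these progressions are unions of $q$-cells. Choosing the best nilsequence on each $q$-cell gives a member of $\Nil_K$ that is not orthogonal to $F_1$.
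\end{proof}

\begin{lemma}\label{lem:many}
Let $x_j+Q_1,\dots,x_j+Q_k$ be distinct forms of level $j$, and let $y$ be uniform in its range. There is $\sigma$ such that $\int\prod_iS^{Q_i(y)}F_i=0$ whenever the $F_i$ are bounded and $F_1\perp\Nil_\sigma$.
\end{lemma}

\begin{proof}
The case $k=1$ is clear. Otherwise choose an integer vector $e$ at which none of the top homogeneous parts of the $Q_i-Q_{i'}$, for the ordinary degree, vanishes. Let $\lambda$ be a new step variable, uniform in $W\cdot[N^{2\eps/3}]$. For each fixed $t$, replacing $y$ by $y+t\lambda e$ leaves the integral unchanged.

Let $\mathcal L$ be the finite rank lattice of integer polynomials in $(y,\lambda)$ that have weight less than $\theta_j$ and vanish when all step variables do. The limiting joint distribution of the values $F_i(x+Q(y,\lambda))$, $Q\in\mathcal L$, defines a measure preserving $\mathcal L$-system. In this system our integral equals, for every $t$, the multiple correlation along the polynomial sequences $t\mapsto Q_i(y+t\lambda e)\in\mathcal L$. The difference of any two of these has as its leading coefficient a non-zero multiple of some $\lambda^a$, with $1\le a<\theta_j/\eps$.

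By a theorem of Donoso, Ferr\'e Moragues, Koutsogiannis and Sun \cite[Theorem 2.5]{dfks}, such a correlation has Ces\`aro mean zero if a certain box seminorm of $F_1$ vanishes. This seminorm has bounded order, and its directions are the primitive lattice vectors along those leading coefficients, say $\lambda^{a_1},\dots,\lambda^{a_l}$. By \cite[Lemma 1]{host}, its $2^l$th power is an iterated Ces\`aro limit, over $n_1,\dots,n_l\ge1$, of
\[\int\prod_{\xi\in\{0,1\}^l}S^{\xi_1n_1\lambda^{a_1}+\dots+\xi_ln_l\lambda^{a_l}}F_1.\]
Each of these integrals vanishes by Lemma \ref{lem:one}, with $\sigma$ independent of the $n_i$.
\end{proof}

\subsection*{Unbounded functions}
We pass to unbounded functions by a form of the densification method of Conlon, Fox and Zhao \cite{cfz}, which was applied to polynomial patterns in \cite{tz-narrow}.

Call a random shift $h$ \emph{diffuse} if there are a fixed $c>0$ and an integer $1\le q\le W^{1/c}$ such that
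\[\Prob(h\equiv a\bmod p)\le c^{-1}\min(p,N)^{-c}\]
for all $a$ and all primes $p\nmid q$. Adding an independent shift preserves this property. A random tuple is \emph{separated} if all its pairwise differences are diffuse.

Let $\mu=(1+\rho)/2$, with $\rho$ as in Lemma \ref{lem:sieve}, so that $1+\Lambda\ll_t\mu$. For every separated tuple of length at most $t$,
\begin{equation}\label{eq:mu}
\int\prod_iS^{h_i}\mu=1.
\end{equation}
Indeed, the primes dividing $q$ are negligible by \eqref{eq:few}. For the others we use the bound $\exp(K\sum p^{-1})-1\ll_K\sum p^{-1}(\log p)^K$, which holds for any finite set of primes by telescoping and Mertens' theorem. The expected error in Lemma \ref{lem:sieve} is then
\[\ll o(1)+\sum_{w\le p\le R^{\log R}}p^{-1}(\log p)^{O(1)}\min(p,N)^{-c}=o(1).\]

\begin{lemma}\label{lem:words}
Let $t\ge k2^{2^k}$, let $(h_1,\dots,h_k)$ be separated, and let $|f_1|,\dots,|f_{k-1}|\le\mu$ and $f_k=\mu-1$. Then $\int\prod_iS^{h_i}f_i=0$.
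\end{lemma}

\begin{proof}
Take independent copies $h^{(v)}$ of the tuple, indexed by a finite set $V$. For a word $\xi\in[k]^V$ put $h_\xi=\sum_vh^{(v)}_{\xi_v}$. Distinct words give separated shifts. We consider integrals $\int\prod_\xi S^{h_\xi}F_\xi$ over sets of distinct words, with labels $F_\xi\in\{f_1,\dots,f_k,\mu\}$. The given integral has $|V|=1$.

Suppose that no word labelled $f_k$ has letter $i$ in place $v$. Shift by $-h_i^{(v)}$, so that the factors with $\xi_v=i$ no longer depend on $h^{(v)}$. Bound each of them by $\mu$, and apply Cauchy--Schwarz with their product as weight, replacing $v$ by two places $v',v''$. The weight has integral $1$ by \eqref{eq:mu}. Then shift by $h_i^{(v')}+h_i^{(v'')}$. This bounds the square of the integral by another of the same kind. A word with $\xi_v=i$ becomes one word with letters $(i,i)$ in the new places, labelled $\mu$. A word with $\xi_v=l\ne i$ becomes two words, with letters $(l,i)$ and $(i,l)$ and the old label.

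For $i=1,\dots,k-1$ in turn, perform this operation with letter $i$ at each place present at the start of the round. We claim that at the start of round $i$ no label $f_l$ with $l<i$ remains, and that a word labelled $f_l$ has one letter $l$ and all its other letters less than $i$. Given this, round $i$ relabels every word labelled $f_i$, while words labelled $f_l$ with $l>i$ are duplicated and acquire only the letter $i$. The claim follows by induction, and it shows that every operation is permitted.

After these $2^{k-1}-1$ operations there are at most $t$ words. All labels are $\mu$ or $\mu-1$, and the latter occurs. The final integral is $0$ by \eqref{eq:mu}.
\end{proof}

A \emph{dual function of order $l$} is a function $\E_h\prod_{i\le l}S^{h_i}f_i$, where $(0,h_1,\dots,h_l)$ is separated and $|f_i|\ll1+\Lambda$. Taking independent tuples shows that a product of dual functions is a dual function, and that the orders add. Let $\Psi$ be a fixed linear combination of dual functions of order at most $l$. With $t$ depending only on $l$, Lemma \ref{lem:words} gives $\int\mu\Psi^2=\int\Psi^2$. By Cauchy--Schwarz,
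\begin{equation}\label{eq:dom}
\int(1+\Lambda)|\Psi|\ll_l\|\Psi\|.
\end{equation}
The constant does not depend on the number of terms in $\Psi$ or on their coefficients.

\begin{lemma}\label{lem:dens}
Let $(h_1,\dots,h_k)$ be separated. Suppose that for some $\sigma$ we have $\int\prod_iS^{h_i}F_i=0$ whenever the $F_i$ are bounded and $F_1\perp\Nil_\sigma$. Then $\int\prod_iS^{h_i}f_i=0$ whenever $f_1=\nu-1$ and $|f_2|,\dots,|f_k|\ll1+\Lambda$.
\end{lemma}

\begin{proof}
First let $|f_2|,\dots,|f_k|\le1$, and put $\D=\E_h\prod_{i\ge2}S^{h_i-h_1}f_i$. The projection of $\D$ onto the closure of $\Nil_\sigma$ is a limit of members of $\Nil_\sigma$, which we may truncate to $[-1,1]$. By a diagonal argument it is represented by a bounded function $\D'$. The hypothesis with $F_1=\D-\D'$ gives $\|\D-\D'\|^2=\int(\D-\D')\D=0$. So for every $\tau>0$ there is $F\in\Nil_\sigma$ with $\|\D-F\|\le\tau$.

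On a $\sigma$-step nilmanifold, the point $g^lz$ is a fixed continuous function of the points $g^{l+\xi\cdot a}z$, $0\ne\xi\in\{0,1\}^{\sigma+1}$, for every $a\in\Z^{\sigma+1}$. This function has compact domain \cite[Proposition 11.5]{gt-lin}. Apply the Stone--Weierstrass theorem to a finite net of the functions $\Phi$ that occur in $F$. We obtain a linear combination $\Psi$ of dual functions
\[\E_{a\in[H^{1/2}]^{\sigma+1}}\prod_{\xi\ne0}S^{q\,\xi\cdot a}F_\xi,\qquad F_\xi\text{ bounded},\]
such that $|F-\Psi|\le\tau$ except near the ends of the $q$-cells. Here $q$ is the modulus of $F$, and one of the $F_\xi$ records which member of the net is used on the current cell. The exceptional set has density $O(N^{-c})$. By \eqref{eq:orth} and \eqref{eq:dom},
\[\Bigl|\int(\nu-1)\D\Bigr|\le\Bigl|\int(\nu-1)F\Bigr|+O(\tau)+O_{k,\sigma}(\|\D-\Psi\|)\ll_{k,\sigma}\tau.\]
This proves the lemma when $f_2,\dots,f_k$ are bounded.

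Now allow $f_2,\dots,f_k$ to be unbounded, one at a time. Suppose that the integral vanishes for every bounded function in place $l$, the other functions being fixed. Then $\D_l=\E_h\prod_{i\ne l}S^{h_i-h_l}f_i$ satisfies $\int|\D_l|=0$. Also $\int\D_l^4<\infty$ by \eqref{eq:mu}, so $\|\D_l\|=0$ by H\"older's inequality. By \eqref{eq:dom}, $\int f_l\D_l=0$ whenever $|f_l|\ll1+\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:forms}]
We use induction on the level $j$, the case $j=0$ being known. Let a system consist of forms $x_j+Q_1,\dots,x_j+Q_k$ and a system $\Sy'$ of forms of lower level. By induction $\E\,\nu_{\Sy'}=1+o(1)$. Choose $y$ with probability proportional to $\nu_{\Sy'}(y)$, and put $h_i=Q_i(y)$. We must show that $\int\prod_iS^{h_i}\nu=1$. On writing $\nu=1+(\nu-1)$ and telescoping, it suffices to check the hypotheses of Lemma \ref{lem:dens}, for any ordering of the $Q_i$.

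We first check that $(h_1,\dots,h_k)$ is separated. Bound $\nu_{\Sy'}$ by a constant times a product of factors $1+\Lambda$, and expand. Modulo a prime $p'\ge w$, each argument of $\Lambda$ vanishes with density $1/p'$, and any two vanish together with density $O(p'^{-2})$. Let $w\le p\le H$ be prime. Sieving by the primes in $[w,N^c]$ other than $p$, with $c$ small \cite[Fundamental Lemma 6.3]{ik}, shows that $\nu_{\Sy'}$ has mean $O(1)$ on each class of $y$ modulo $p$. The non-constant polynomial $Q_i-Q_{i'}$ takes any given value on a proportion $O(1/p)$ of these classes. Hence $\Prob(h_i-h_{i'}\equiv a\bmod p)\ll1/p$. For $p>H$, the pointwise bound $\nu_{\Sy'}\le(\log N)^{O(1)}$ shows that this probability is at most $(\log N)^{O(1)}/H$. So the tuple is separated.

Next let $F_1,\dots,F_k$ be bounded. Introduce a new step variable $s_0$. Let $\gamma_i$ have $j$th coordinate $x_j+Q_i$, and $l$th coordinate $x_l+s_0$ for $l\ne j$. Then $F_i(x_j+Q_i)$ is a function of $\gamma_i$, and no form in $\Sy'$ is a coordinate of $\gamma_i$. Proposition \ref{prop:delete} at level $j-1$ deletes all of $\Sy'$. Thus $\int\prod_iS^{h_i}F_i$ is unchanged if $y$ is chosen uniformly instead, and Lemma \ref{lem:many} supplies the remaining hypothesis.
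\end{proof}

\section{Concluding remarks}

The condition $\alpha\cdot\theta<\theta_j$ cannot be dropped. Take $\theta=(1,1)$, and let $A$ consist of the pairs of primes in $(N/2,N]^2$, for $N$ in a lacunary sequence. Then $A$ has positive relative upper density, but contains no pair $(a,c)$, $(a,c+am)$ with $m\ne0$.

Our steps can be any small power of $N$. We do not obtain the polylogarithmic steps known for the configurations of \cite{tz-narrow,lmpp}, because the constant in Lemma \ref{lem:bt} is of order $\log N/\log H$. Nor does the proof give an asymptotic formula, or an explicit dependence of $c$ on $\delta$.

\section*{Appendix: A Brun--Titchmarsh inequality for nilsequences}

The sieve below has level $H^{1/2}$ whatever the nilmanifold, and this makes $C$ independent of $\kappa$. Its input is the Type I argument of Green and Tao \cite[Section 3]{gt-mob}; see also \cite{mstt} for short intervals. We use the terminology of \cite{gt-nil}.

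\begin{proof}[Proof of Lemma \ref{lem:bt}]
It suffices to treat one $q$-cell $\{a+ql:l\in[L]\}$, with $(a,q)=1$, on which $F$ is a nilsequence in $l$. Implied constants may depend on $\kappa$. Let $K$ be a large constant.

We use the factorisation theorem \cite[Theorem 1.19]{gt-nil} in the form derived in \cite[Section 2]{gt-mob}. It gives $M$ with $(\log N)^3\le M\le(\log N)^{O_K(1)}$, an integer $q'\le M$, and a partition of $[L]$ into progressions $P$ of difference $q'$ and length at least $L/M^{O(1)}$. At the $l$th point of $P$,
\[F=\Phi_P(g_P(l)\Gamma_P)+O(1/M).\]
Here $G_P/\Gamma_P$ has bounded dimension and degree and an $M^{O(1)}$-rational Mal'cev basis. The function $0\le\Phi_P\le\kappa$ has Lipschitz norm $M^{O(1)}$, and the polynomial sequence $g_P$ is totally $M^{-K}$-equidistributed. The exponents written $O(1)$ do not depend on $K$.

Let $1\le D\le H^{1/2}$. We claim that for all but at most $D/M$ integers $d\in[D,2D)$, the mean of $\Phi_P(g_P(l)\Gamma_P)$ on every class modulo $d$ is within $1/M$ of the Haar integral of $\Phi_P$.

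Suppose not. Apply \cite[Theorem 2.9]{gt-nil} to the offending sequences $g_P(a_d+dl)$, where $|a_d|\le d$, and use the pigeonhole principle. We obtain a non-trivial horizontal character $\chi$ of size $M^{O(1)}$ such that, for at least $D/M^{O(1)}$ values of $d$ and all $i\ge1$, the coefficient of $l^i$ in $\chi(g_P(a_d+dl))$ is within $M^{O(1)}(D/|P|)^i$ of an integer.

Write $\chi(g_P(l))=\sum_i\alpha_il^i$, and let $\|\cdot\|$ now denote distance to $\Z$. We show by downward induction that, after multiplying $\chi$ by a positive integer of size $M^{O(1)}$,
\[\|\alpha_i\|\le M^{O(1)}|P|^{-i}\qquad(i\ge1).\]
If this holds for all larger indices, then $\|\alpha_id^i\|\le M^{O(1)}(D/|P|)^i$ for the above values of $d$. Sums of boundedly many of these powers $d^i$ cover $D^i/M^{O(1)}$ integers of size $O(D^i)$ \cite[Lemma 3.3]{gt-mob}. Vinogradov's lemma \cite[Lemma 3.4]{gt-mob} then gives the bound for $i$. It follows that $\chi\circ g_P$ is almost constant modulo $1$ on an interval of length $|P|/M^{O(1)}$. For large $K$ this contradicts total equidistribution, which proves the claim.

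Now apply an upper bound sieve of dimension one and level $H^{1/2}$, with coefficients bounded by $1$ \cite[Fundamental Lemma 6.3]{ik}, to the integers $a+ql$, $l\in P$, weighted by $\Phi_P$. By the claim, the remainders sum to $O(|P|M^{-1}\log N)$. If these integers are coprime to $qq'$, we get
\[\E_P\Lambda F\le\frac{C_0}{\eps}\cdot\frac{\phi(W)}{W}\cdot\frac{qq'}{\phi(qq')}\,\E_PF+o(1)\]
with $C_0$ absolute. Otherwise $\Lambda$ vanishes on them. By \eqref{eq:few} we have $q/\phi(q)=(1+o(1))W/\phi(W)$. Summing over $P$ gives
\[\E_{[L]}\Lambda F\le\frac{2C_0}{\eps}\,\E_{[L]}\beta F+o(1),\qquad \beta(l)=\prod_{p\mid q',\ p\nmid q}\frac{p}{p-1}\,1_{p\nmid a+ql}.\]

It remains to remove $\beta$. Its period is at most $M$, and it involves only primes $p\ge w$. So the product of $\beta$ over any set of vertices of a cube of fixed dimension has mean $\prod_p(1+O(p^{-2}))+o(1)=1+o(1)$. Hence $\|\beta-1\|_{U^{\sigma+1}[L]}=o(1)$ for each fixed $\sigma$, while $\E_{[L]}|\beta-1|\ll1$. By \cite[Corollary 11.6]{gt-lin}, such a function has correlation $o(1)$ with nilsequences of bounded complexity. Thus $\E_{[L]}\beta F=\E_{[L]}F+o(1)$, and the lemma follows.
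\end{proof}

\end{document}
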